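\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[lem]{}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\newtheorem{claim}{Claim}[lem]
\numberwithin{equation}{lem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
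\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Var}{\mathrm{V}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\sing}{\mathrm{sing}}

\title[Bloch's formula with modulus]{Bloch's formula with modulus for normal varieties and arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal integral scheme of dimension $d$, separated and of finite type over a field or over $\Z$, and let $I\neq 0$ be an ideal sheaf. For all $n\ge 0$ we identify $H^d(X,K^M_{d+n}(\sO_X,I))$ with the Chow group of zero-cycles with coefficients in $K^M_n$ and modulus $IJ$. Here $J$ is a fixed ideal defining the singular locus, for instance the Jacobian ideal if the base is a perfect field. The factor $J$ cannot be omitted. For regular schemes, including ramified ones in mixed characteristic, this is Bloch's formula with an arbitrary modulus.
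\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Class field theory describes the abelian coverings of a regular arithmetic scheme $U$ of dimension $d$ in two ways. Let $X$ be a normal compactification of $U$, and let $D$ run through the closed subschemes with support $X\setminus U$. Kato and Saito \cite{KS} work with the top cohomology of the relative Milnor $K$-sheaves $K^M_d(\sO_X,I_D)$. Wiesend \cite{Wie} and Kerz--Saito \cite{KeS} use only points and curves, which leads to the Chow groups with modulus $\CH_0(X|D)$. Both kinds of groups are also defined over other bases and for non-proper $X$. Closed points of $U$ have cohomology classes, and one asks whether these induce an isomorphism
\[cyc_{X|D}:\CH_0(X|D)\longrightarrow H^d(X_\Nis,K^M_d(\sO_X,I_D)).\]
This statement is called Bloch's formula with modulus. Kerz and Saito asked for it in the limit over $D$, for varieties over a perfect field \cite[Question V]{KeS}. The formula has been proved when
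\begin{enumerate}[label=(\arabic*)]
\item $D=\emptyset$ and $X$ is smooth over a field or over an excellent Dedekind ring \cite{Ka86};
\item $X$ is a smooth quasi-projective surface over a field \cite{BKS}, see also \cite{Kr}, \cite{GKR};
\item $X$ is smooth over an algebraically closed field, and either $X$ is affine, or $X$ is projective and $D$ is integral \cite{GK20};
\item $X$ is smooth and projective over a finite field or its algebraic closure \cite[Theorem 1.1]{GK22}.
\end{enumerate}
In (2)--(4), $D$ is a Cartier divisor. For normal projective varieties over a finite field, Gupta and Krishna obtain an isomorphism of pro-groups \cite[Theorem 1.2]{GK22}. Over an arbitrary field and in any dimension, R\"ulling and Saito \cite[Theorem 1.1]{RS} showed that $cyc_{X|D}$ is well defined if $X$ is smooth and $D$ has simple normal crossing support.

We determine the cohomology group for all normal varieties and all normal arithmetic schemes, and in all weights $\ge d$. For an ideal $I=I_D$ and $n\ge 0$, let $C_n(X,I)$ be the quotient of $\bigoplus_x K^M_n(k(x))$, where $x$ runs through the closed points of $X$ outside $D$, by the boundaries of those symbols on curves which satisfy the modulus condition (see \ref{para:C}). Thus $C_0(X,I_D)=\CH_0(X|D)$.

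\begin{thm}[Theorem \ref{thm:main} and Lemma \ref{lem:J}]\label{intro:main}
Let $X$ be a normal integral scheme of dimension $d$, separated and of finite type over a field or over $\Z$. There is an ideal $J\subset\sO_X$ with zero set $X_\sing$ such that, for every ideal $I\ne0$ and every $n\ge0$, the classes of closed points induce isomorphisms
\[C_n(X,IJ)\xrightarrow{\simeq}H^d(X_\Zar,K^M_{d+n}(\sO_X,I))\xrightarrow{\simeq}H^d(X_\Nis,K^M_{d+n}(\sO_X,I)).\]
Over a perfect field $k$ one can take the Jacobian ideal $J=\Fitt_d(\Omega^1_{X/k})$.
\end{thm}

If $X$ is regular, then $J=\sO_X$. So $cyc_{X|D}$ exists and is bijective for every nowhere dense closed subscheme $D$. No projectivity is needed, and in mixed characteristic there is no condition on the fibres over $\Z$. In the regular case the base can be any excellent ring, subject to the condition on dimensions in \ref{para:adm}.

If $X$ is singular, a correction of the modulus is necessary: for a hyperplane section $D$ through the vertex of the cone over the complex Fermat quartic, $cyc_{X|D}$ does not exist. Cones of higher degree show that the Jacobian ideal is close to optimal (Example \ref{ex:cone}). The correction disappears in the limit, so the question of Kerz and Saito has a positive answer, even without normality.

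\begin{cor}[Corollary \ref{cor:pro}]
Let $X$ be an integral scheme of dimension $d$, separated and of finite type over a field or over $\Z$. Let $D\subset X$ be a closed subscheme whose complement is non-empty and regular. Then for every $n\ge0$ there is an isomorphism of pro-groups
\[\{C_n(X,I_D^m)\}_m\cong\{H^d(X_\Nis,K^M_{d+n}(\sO_X,I_D^m))\}_m.\]
\end{cor}

As in \cite{Ka86} and \cite{KS}, we compute top cohomology by induction over punctured local schemes. Each step raises $n$ by one, so all $n$ are needed even for the case $n=0$. The induction reduces the theorem to statements about surfaces.

The first of these is a local reciprocity law with values in $C_n(X,I)$, proved in \S\ref{sec:rec}. It yields the inverse of the cycle map. We formulate it with local symbols modelled on Wiesend's class group. Their functoriality rests on a sharpening of Kato's theorem on norms \cite{Ka83}, given in \S\ref{sec:dvf}.

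In \S\ref{sec:curves} we prove a vanishing statement, which yields the cycle map, and a purity statement, which replaces the Gersten conjecture. From \cite[proof of Theorem 3.2]{RS} we take the idea of embedding the normalization of a curve in a smooth $X$-scheme and forming a symbol from its equations and a lift of the given function. In place of the projective bundle formula used there, we cut down to a surface which is finite over the local scheme. The role of the Jacobian ideal is analogous to its role in \cite{LS}. For normal surfaces, a description of zero-cycles through a thickened exceptional divisor goes back to Krishna and Srinivas \cite{KrS}. The induction is carried out in \S\ref{sec:cycle}.

\section{Relative Milnor $K$-theory of discrete valuation fields}\label{sec:dvf}

We write $K_r(F)$ for the Milnor $K$-group of a field $F$, and $K_r(x)$ for $K_r(k(x))$. Discrete valuations are normalized. We use the standard properties of norms and tame symbols, Weil reciprocity, and the fact that the Gersten sequence of an excellent scheme is a complex; see \cite[Chapter 7]{GS} and \cite[\S1]{Ka86}.

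\begin{para}\label{para:UV}
Let $v$ be a discrete valuation on $F$ and let $r\ge1$. For $m\ge1$ consider the subgroups
\[U^m_v=\{1+\fm_v^m,F^\times,\dots,F^\times\},\qquad V^m_v=\{1+\fm_v^m,\sO_v^\times,\dots,\sO_v^\times\}\]
of $K_r(F)$ generated by the indicated symbols. Put $V^0_v=\{\sO_v^\times,\dots,\sO_v^\times\}$. This is the kernel of the tame symbol $\partial_v$ \cite[Proposition 7.1.7]{GS}.

For $c,s\in\fm_v$ with $s\ne0$, the Steinberg relation for $s(1+c)/(1+cs)$ gives the known identity (cf.\ \cite[Lemma 2.5]{RS})
\begin{equation}\label{eq:id}
\{1+cs,s\}=\Big\{1+\frac{c(1-s)}{1+cs},\ \frac{1+cs}{1-s}\Big\}.
\end{equation}
Hence $U_v^{m+1}\subset V^m_v$ for $m\ge1$. This also holds for $m=0$, as $\partial_v(U^1_v)=0$. The group $K_r(F)/U^m_v$ is the quotient of $(F^\times/(1+\fm_v^m))^{\otimes r}$ by the Steinberg relations, so it does not change if $F$ is henselized or completed. The same is then true of $K_r(F)/V^m_v$.
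\end{para}

The next lemma is a form of weak approximation. We give a proof, since we need it for arbitrary residue fields.

\begin{lem}\label{lem:approx}
Let $W$ be a finite set of discrete valuations on $F$, let $m_w\ge0$ for $w\in W$, and let $r\ge1$. Then
\[K_r(F)\to\bigoplus_{w\in W}K_r(F)/V_w^{m_w}\]
is surjective. Its kernel is generated by the symbols $\{f,g_1,\dots,g_{r-1}\}$ such that, for every $w\in W$, all entries are $w$-units and $w(f-1)\ge m_w$.
\end{lem}

\begin{proof}
We may assume $W\ne\emptyset$. Let $V$ be the group generated by these symbols. Put $M=\max m_w+2r$, $H_w=1+\fm_w^M$ and $H=\bigcap_w H_w$. The group $F^\times$ is generated by the elements $s$ with $w(s)\in\{1,2\}$ for all $w$. In a symbol $\{1+x,s_1,\dots,s_{r-1}\}$ with $1+x\in H$ and with $s_i$ of this kind, \eqref{eq:id} replaces the $s_i$ one after the other by units, and each step lowers $w(x)$ by at most $2$. Thus $H\cdot K_{r-1}(F)\subset V$.

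By weak approximation $F^\times/H=\prod_w\Gamma_w$, where $\Gamma_w=F^\times/H_w$. We show that $\Gamma_w\cdot\Gamma_{w'}=0$ in the ring $K_*(F)/(H)$ for $w\ne w'$. It suffices to multiply $a\in\Gamma_w$ and $b\in\prod_{w'\ne w}\Gamma_{w'}$ all of whose components have valuation $\ge M$, since such elements generate. Choose $z\in F$ such that $z$ represents $a$ at $w$ and $1-z$ represents $b$ at all $w'\neq w$. The classes of $z$ and $1-z$ in $F^\times/H$ are then $a$ and $b$, so $a\cdot b=0$.

Next let $z\in F\setminus\{0,1\}$. Choose $z'\ne0,1$ close to $z$ at $w$ and close to $1$ at all $w'\neq w$. The relation $\{z',1-z'\}=0$ and the preceding paragraph show that the $\Gamma_w$-components of $z$ and $1-z$ have product zero. The inclusions $\Gamma_w\subset F^\times/H$ therefore induce a surjection
\[\bigoplus_wK_r(F)/U^M_w\to K_r(F)/H\cdot K_{r-1}(F).\]
The natural map in the other direction is left inverse to it, so both are bijective. They identify $\bigoplus_wV_w^{m_w}/U_w^M$ with $V/H\cdot K_{r-1}(F)$, as one sees on generators.
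\end{proof}

\begin{lem}\label{lem:norm}
Let $L/K$ be a finite extension of complete discrete valuation fields with ramification index $e$. Then $\Nm_{L/K}(V_L^{em})\subset V_K^m$ for all $m,r\ge1$.
\end{lem}

\begin{proof}
Kato proved that $\Nm_{L/K}(U_L^{ei})\subset U^i_K$ for all $i\ge1$; see \cite[Proposition 2]{Ka83} or \cite[Theorem 1.1]{Mor}. So we may assume $r\ge2$. For a complete discrete valuation field with residue field $k$ and prime element $\pi$, and for $i\ge1$, there are surjections
\begin{equation}\label{eq:gr}
\Omega^{r-1}_k\to V^i/U^{i+1},\qquad \Omega_k^{r-2}\to U^i/V^i,
\end{equation}
which send $a\dlog b_1\dlog b_2\cdots$ to $\{1+\pi^i\tilde a,\tilde b_1,\tilde b_2,\dots\}$ and to $\{1+\pi^i\tilde a,\pi,\tilde b_1,\tilde b_2,\dots\}$, respectively. See \cite[(4.1)--(4.3)]{BK}; the argument there works in all characteristics. For a unit $a$ we have $i\{1+\pi^ia,\pi\}=-\{1+\pi^ia,-a\}$. Hence $U^i=V^i$ if $i\ne0$ in $k$. This settles the case of residue characteristic $0$.

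Let $l/k$ be the residue extension, of characteristic $p>0$, and let $\pi$ be a prime element of $K$. Put $P=U_L^{em}\cap\Nm_{L/K}^{-1}(V^m_K)$. By Kato's theorem and \eqref{eq:gr}, $P$ contains $U_L^{e(m+1)}$ and $pU_L^{em}$. For $z\in\sO_L$ we have $\Nm(1+\pi^mz)\equiv1+\pi^m\Tr(z)$ mod $\pi^{m+1}$. By the projection formula, $P$ therefore contains the following symbols, where $u_j\in\sO_K^\times$:
\begin{enumerate}[label=(\alph*)]
\item $\{1+\pi^mz,u_1,\dots,u_{r-1}\}$;
\item $\{1+\pi^mz,b,u_2,\dots,u_{r-1}\}$ for $b\in K^\times$, provided that $\Tr(z)\in\fm_K$.
\end{enumerate}
The condition in (b) holds if $z\in\fm_L$ or if $l/k$ is inseparable. We first prove $V_L^{em}\subset P$ in three cases.

\emph{First case: $L/K$ is unramified.} Then $\Omega_l^{r-1}=l\otimes_k\Omega_k^{r-1}$, so $V_L^m/U_L^{m+1}$ is generated by the symbols (a).

\emph{Second case: $[L:K]=p$ and $l/k$ is inseparable.} Then $e=1$ and $l=k(\bar y)$ with $y\in\sO_L^\times$. By \eqref{eq:gr}, $V_L^m/U_L^{m+1}$ is generated by the symbols (a) and the symbols
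\[\sigma_i=\{1+\pi^may^i,y,u_2,\dots,u_{r-1}\},\qquad a\in\sO_K^\times,\quad 0\le i<p.\]
We have $\sigma_0\in P$ by the projection formula. For $i>0$ the element $i\sigma_i=-\{1+\pi^may^i,-\pi^ma,u_2,\dots\}$ lies in $P$ by (b), hence so does $\sigma_i$.

\emph{Third case: $l=k$, and $e=p$ or $p\nmid e$.} Suppose $U_L^{i+1}\subset P$, where $em\le i<e(m+1)$. Then $V^i_L\subset P$ by \eqref{eq:gr} and (a). If $i>em$, we also get $U_L^i\subset P$. Indeed, for $e=p$ we have $p\nmid i$, so $U^i_L=V^i_L$. For $p\nmid e$, the group $e\cdot(U_L^i/V_L^i)$ is generated by symbols (b), and $pU^i_L\subset P$. We conclude by descending induction on $i$.

The assertion is transitive in towers. Hence it holds for extensions of degree prime to $p$ and for towers of extensions of degree $p$. In general, take the Galois closure of the separable part of $L/K$, and let $K'$ be the fixed field of a Sylow $p$-subgroup. Then $L\otimes_KK'=\prod L_j$, where each $L_j/K'$ is a tower of extensions of degree $p$. For $\alpha\in V_L^{em}$ we obtain
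\[[K':K]\,\Nm_{L/K}(\alpha)=\sum_j\Nm_{K'/K}\Nm_{L_j/K'}(\alpha_{L_j})\in V_K^m.\]
As $p\alpha\in P$ and $p\nmid[K':K]$, it follows that $\alpha\in P$.
\end{proof}

\section{Local reciprocity for zero-cycles with modulus}\label{sec:rec}

From now on we fix $\tau\in\{\Zar,\Nis\}$. For a point $x$ of a scheme $X$, we let $X_x$ be the spectrum of $\sO_{X,x}$ if $\tau=\Zar$, and of its henselization if $\tau=\Nis$. We put $X_x^\circ=X_x\setminus\{x\}$. The sets of points of dimension $i$ and of codimension $i$ are $X_{(i)}$ and $X^{(i)}$. Ideals are coherent, $\Var(I)$ is the zero set of $I$, and the extension of $I$ to an $X$-scheme is again called $I$.

\begin{para}\label{para:adm}
We call a scheme $X$ \emph{admissible} if it is finite dimensional, separated and of finite type over an excellent ring, and if $\dim\overline{\{x\}}=\dim\overline{\{y\}}+1$ whenever $y$ has codimension one in $\overline{\{x\}}$. Separated schemes of finite type over a field or over $\Z$ are admissible. So are spectra and punctured spectra of excellent local rings, in particular $X_x$ and $X_x^\circ$ for admissible $X$. By the dimension formula, a scheme proper over an admissible scheme is admissible.
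\end{para}

\begin{para}\label{para:C}
Let $X$ be admissible, $I\subset\sO_X$ an ideal and $D=\Var(I)$. A \emph{place} of a point $c\in X\setminus D$ is a point $v$ of codimension one on the normalization of $\overline{\{c\}}$. Since $X$ is separated, distinct places define distinct valuations of $k(c)$. The finitely many places with $v(I)>0$ are called \emph{boundary places}. For $r\ge 1$ put
\[G_r(c,I)=\bigcap_{v(I)>0}V_v^{v(I)}\subset K_r(c).\]
For $n\ge0$ let $Z_n(X,I)=\bigoplus_{x\in X_{(0)}\setminus D}K_n(x)$. For $c\in X_{(1)}\setminus D$ let $\partial:K_{n+1}(c)\to Z_n(X,I)$ be the sum of the maps $\Nm_{k(v)/k(x)}\circ\partial_v$ over the places $v$ whose image $x$ is not in $D$. We define
\[C_n(X,I)=\Coker\Big(\partial:\bigoplus_{c\in X_{(1)}\setminus D}G_{n+1}(c,I)\to Z_n(X,I)\Big).\]
For $n=0$ this is the group $\CH_0(X|D)$ of \cite{KeS} and \cite[3.1]{RS}.
\end{para}

\begin{para}\label{para:symb}
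To a place $v$ of $c\in X_{(1)}\setminus D$ we attach a \emph{local symbol}
\[\lambda_v:K_{n+1}(c)/V_v^{v(I)}\to C_n(X,I).\]
If $v$ lies over $x\notin D$, then $\lambda_v(\alpha)$ is the class of $\Nm_{k(v)/k(x)}\partial_v\alpha$. If $v$ is a boundary place, use Lemma \ref{lem:approx} to choose $\beta\in\alpha+V_v^{v(I)}$ which lies in $V_w^{w(I)}$ for all other boundary places $w$. Then $\lambda_v(\alpha)$ is the class of $-\partial\beta$; it does not depend on $\beta$. By construction
\begin{equation}\label{eq:rec}
\sum_v\lambda_v(\alpha)=0\qquad\text{for all }\alpha\in K_{n+1}(c).
\end{equation}
By \ref{para:UV}, $\lambda_v$ is also defined on $K_{n+1}$ of the henselization and of the completion of $k(c)$ at $v$.

Let $\pi:Y\to X$ be proper. Norms define a map $\pi_*:Z_n(Y,I)\to Z_n(X,I)$. Let $c'\in Y_{(1)}$ with $c=\pi(c')\notin D$. If $c$ is closed, then $\pi_*\partial$ vanishes on $K_{n+1}(c')$ by Weil reciprocity. Otherwise $k(c')/k(c)$ is finite and $\pi_*\partial=\partial\Nm$. After completion at a place $v$ of $c$, the norm $\Nm$ becomes the sum of the local norms $\Nm_{v'/v}$ over the places $v'|v$. Hence Lemma \ref{lem:norm} shows that $\pi_*$ descends to $C_n(Y,I)\to C_n(X,I)$, and that
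\begin{equation}\label{eq:push}
\pi_*\circ\lambda_{v'}=\lambda_v\circ\Nm_{v'/v}.
\end{equation}

Finally let $x\in X_{(0)}$. A closed point of $X_x^\circ$ outside $D$ lies over some $c\in X_{(1)}\setminus D$. The places of the points of $X_x$ over $c$ correspond bijectively to the places of $c$ over $x$, and corresponding places have the same completion. Summing their local symbols, we get
\[\lambda_x:Z_{n+1}(X_x^\circ,I)\to C_n(X,I).\]
\end{para}

We will show that $\lambda_x$ factors through $C_{n+1}(X^\circ_x,I)$. This needs two moving lemmas.

\begin{lem}\label{lem:coprime}
Let $(A,\fm)$ be a noetherian normal local domain of dimension two with fraction field $F$, and let $I\ne0$ be an ideal. Let $W$ be the set of height one primes containing $I$. Let $E\subset F^\times$ be the group of elements which are units at all $w\in W$, and put $H=\{f\in E: w(f-1)\ge w(I)\text{ for all }w\in W\}$. Then $\{H,E\}\subset K_2(F)$ is generated by the symbols $\{f,g\}$, $f\in H$, $g\in E$, such that $\dv f$ and $\dv g$ have no common component.
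\end{lem}

\begin{proof}
Call such symbols coprime. Let $f\in H$ and $g\in E$. We use induction on the number of common components. Let $P$ be one of them; note that $P\notin W$. By approximation in Krull domains \cite[Theorem 12.6]{Mat}, there is an $\varepsilon\in F^\times$ which has a simple pole at $P$ and no other pole, vanishes along all other components of $\dv f$ and $\dv g$, and satisfies $w(\varepsilon)\ge w(I)$ for $w\in W$. Choose $a\in\fm$ outside $P$ and outside the primes in $W$. Put
\[h=1+\varepsilon,\qquad h'=1-ah.\]
Then $h$ and $h'/(1-a)$ lie in $H$. Both $h$ and $h'$ have polar divisor $P$, they have no common zero, and they are units along the other components of $\dv f$ and $\dv g$. From $\{ah,h'\}=0=\{a,1-a\}$ we get
\[\{h,h'\}=\{h'/(1-a),a\}.\]
The right side is coprime, since $h'=1$ along the zeros of $a$. With $i=v_P(f)$, $j=v_P(g)$, $f_1=fh^i$ and $g_1=g(h')^j$ we have
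\[\{f,g\}=\{f_1,g_1\}-i\{h,g_1\}-j\{f_1,h'\}+ij\{h,h'\}.\]
The two middle symbols are coprime, and $f_1,g_1$ have fewer common components than $f,g$.
\end{proof}

In the rest of this section a \emph{surface} is a normal integral admissible scheme of dimension two. Given an ideal $\fa$, we say that a rational function is \emph{$\fa$-trivial} at a point $z$ if it lies in $\sO_z^\times\cap(1+\fa_z)$. ``Along a curve'' means at its generic point.

\begin{lem}\label{lem:move}
Let $S$ be a surface in which every finite set lies in an affine open subset. Let $I\ne0$ be an ideal, $D=\Var(I)$, $\fa\in\{I,\sO_S\}$ and $N\ge1$. Let $x\in D$ be closed and let $T\subset D\setminus\{x\}$ be a finite set of closed points. Assume that $h\in k(S)^\times$ is $\fa$-trivial along the curves in $D$ through $x$, and that no component of $\dv h$ through $x$ meets $T$. Then there is an $h'\in k(S)^\times$ which is $\fa$-trivial along all curves in $D$ and satisfies
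\[h'/h\in1+\fm_x^N\fa_x,\qquad h'\in1+\fm_y^N\fa_y\quad(y\in T).\]
\end{lem}

\begin{proof}
Let $T'$ consist of $T\cup\{x\}$ and the generic points of those curves in $D$ which miss $T\cup\{x\}$. Let $B$ be the semi-local ring of $S$ at $T'$, with radical $\fr$. Put $h_x=h$, and $h_y=1$ for the other $y\in T'$. By assumption, $h_y/h_{y'}$ is $\fa$-trivial at every common generization $z$ of two points $y\ne y'$ of $T'$. In particular, the part of $\dv h$ passing through $x$ is a Cartier divisor on $\Spec B$ with local equations $h_y$. As $B$ is semi-local, it is the divisor of a function $h_0$.

For $z$ as above we have $\fr_z=B_z$, so the units $h_y/h_0$ and $h_{y'}/h_0$ have the same image in $(B/\fr^N\fa)_z$. By descent along the faithfully flat map $B\to\prod_{y\in T'}\sO_y$, there is a $b\in B$ with $b\equiv h_y/h_0$ mod $\fm_y^N\fa_y$ for all $y\in T'$. Take $h'=h_0b$.
\end{proof}

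\begin{prop}\label{prop:rec}
Let $X$ be admissible, $I\subset\sO_X$ an ideal, $x\in X_{(0)}$ and $n\ge0$. Then $\lambda_x$ induces a homomorphism $C_{n+1}(X_x^\circ,I)\to C_n(X,I)$.
\end{prop}

\begin{proof}
If $x\notin D$, this holds because the Gersten sequence is a complex. So let $x\in D$. Pullback to the henselization preserves the modulus condition and commutes with $\partial$ and $\lambda_x$. Hence we may assume $\tau=\Nis$.

For a surface $S$ with an ideal $I\ne0$, a closed point $y$ and $\beta\in K_{n+2}(k(S))$, put
\[r_y(\beta)=\sum_{c\in S_{(1)}\setminus \Var(I)}\ \sum_{v|y}\lambda_v(\partial_c\beta)\in C_n(S,I),\]
where $v$ runs through the places of $c$ over $y$. Then $r_y=0$ for $y\notin\Var(I)$, and \eqref{eq:rec} gives
\begin{equation}\label{eq:sum}
\sum_{y\in S_{(0)}}r_y(\beta)=0.
\end{equation}

\emph{Step 1: reduction to a surface.} Let $s\in(X_x^\circ)_{(1)}$ lie outside $D$ and let $\beta\in G_{n+2}(s,I)$. We must show $\lambda_x(\partial\beta)=0$. By Lemma \ref{lem:approx} we may assume
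\[\beta=\{f,g_1,\dots,g_{n+1}\},\]
where, at each boundary place of $s$, $f$ is $I$-trivial and the $g_i$ are units.

Let $S_0$ be the normalization of the closure of the image of $s$ in $X$. The normalization of $\overline{\{s\}}\subset X_x$ is the henselization of $S_0$ at a point over $x$. The entries of $\beta$ are rational functions on a connected affine Nisnevich neighbourhood of this point. That neighbourhood is open in the normalization $S$ of $S_0$ in its function field. We have thus found a surface $S$, a finite map $\pi:S\to X$ and a point $x'$ over $x$ such that $S_{x'}$ is the normalization of $\overline{\{s\}}$ and $f,g_i\in k(S)$. By \eqref{eq:push}, $\lambda_x(\partial\beta)=\pi_*r_{x'}(\beta)$.

We now write $x$ for $x'$ and $D$ for $\Var(I)\subset S$. Along the curves in $D$ through $x$, the function $f$ is $I$-trivial and the $g_i$ are units. We show that these conditions imply $r_x(\beta)=0$.

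\emph{Step 2: separating curves.} By Lemma \ref{lem:coprime} we may assume that $\dv f$ and $\dv g_1$ have no common component through $x$. Let $\Sigma_0$ be the union of the components of $\dv f$ through $x$. Let $\Sigma_1$ be the union of the remaining curves through $x$ which occur in some $\dv g_i$.

By \eqref{eq:push} we may replace $S$ by a surface which is proper and birational over $S$ and isomorphic to it near $x$. Blowing up the finite scheme $(\Sigma_0\cap\Sigma_1)\setminus\{x\}$ makes the strict transforms of $\Sigma_0$ and $\Sigma_1$ disjoint away from $x$. By Chow's lemma in the form \cite[Corollary 2.6]{Con}, a further blow-up outside an affine neighbourhood of $x$ makes $S$ quasi-projective over the base ring. Then we normalize. Now Lemma \ref{lem:move} applies to $S$, and the finite sets
\[T_0=(\Sigma_0\cap D)\setminus\{x\},\qquad T_1=(\Sigma_1\cap D)\setminus\{x\}\]
are disjoint.

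\emph{Step 3: vanishing criteria.} Let $y\in D$ be closed. Then $r_y$ kills a symbol in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item one entry lies in $1+\fm_yI_y$;
\item one entry lies in $1+\fm_y^N$, where $N$ is large enough in terms of the other entries;
\item one entry lies in $1+I_y$, and at most one entry is not in $\sO_y^\times$.
\end{enumerate}
Indeed, if $u\in\sO_y^\times$ and the curve $c$ passes through $y$, then $\partial_c(\{u\}\cdot\gamma)=-\{u|_c\}\cdot\partial_c\gamma$. In case (i) this lies in $U_v^{v(I)+1}\subset V_v^{v(I)}$ for all $v|y$. In case (ii) the same holds once $N>v(I)$ for all places $v|y$ of the finitely many $c\notin D$ with $\partial_c\gamma\ne0$. In case (iii), $\partial_c\gamma$ is a multiple of a symbol of units, so we again get an element of $V_v^{v(I)}$.

\emph{Step 4: moving the entries.} Apply Lemma \ref{lem:move} to $f$ with $\fa=I$ and $T=T_1$. By (i), replacing $f$ by the resulting function does not change $r_x(\beta)$. So we may assume that $f$ is $I$-trivial along all curves in $D$, and that $f\in1+\fm_yI_y$ for $y\in T_1$. Then the set $T_2$ of closed points of $D\setminus\{x\}$ at which $f$ is not $I$-trivial is finite. It contains $T_0$ and is disjoint from $T_1$.

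Next we replace $g_{n+1},\dots,g_2,g_1$, in this order, using Lemma \ref{lem:move} with $\fa=\sO_S$. When it is the turn of $g_i$, the $g_j$ with $j>i$ are already units along all curves in $D$. So there are only finitely many closed points of $D\setminus(\{x\}\cup T_1\cup T_2)$ at which one of them is not a unit; call this set $B_i$. We take
\[T=B_i\quad\text{for }i\ge2,\qquad T=B_1\cup T_2\quad\text{for }i=1.\]
The hypothesis of the lemma holds: $B_i$ misses $\Sigma_0\cup\Sigma_1$, and the components of $\dv g_1$ through $x$ lie in $\Sigma_1$, which misses $T_2$. Each time we take $N$ so large that (ii) applies at $x$ and at the points of $T_2$. Then $r_x(\beta)$ is unchanged.

For the new symbol $\beta$, we have $r_y(\beta)=0$ for $y\in T_1$ by (i), for $y\in T_2$ by (ii), and for all other closed $y\in D\setminus\{x\}$ by (iii). Hence $r_x(\beta)=0$ by \eqref{eq:sum}.
\end{proof}

\section{Curves on normal local schemes}\label{sec:curves}

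\begin{para}\label{para:J}
Let $A$ be an excellent normal local domain of dimension $d\ge1$. A \emph{normalized curve} of $A$ is the normalization $R$ of a one-dimensional quotient $A/\fp$, with $\fp$ prime. It is a semi-local principal ideal domain, finite over $A$. Write $R=A[T_1,\dots,T_N]/\fq$. The prime $\fq$ has height $h=N+d-1$, and we consider the Fitting ideal
\[\fd(R/A)=\Fitt_h(\fq/\fq^2)\subset R.\]
It does not depend on the presentation, because another one satisfies $\fq/\fq^2\oplus R^{N'}\cong\fq'/\fq'^2\oplus R^N$ \cite[Tag 00S5]{St}.

Let $X$ be normal, integral and admissible. We say that an ideal $J\subset\sO_X$ is \emph{of Jacobian type} if $\Var(J)$ is the non-regular locus $X_\sing$, and $JR\subset\fd(R/A)$ for every local ring $A$ of $X$ and every normalized curve $R$ of $A$.

This property passes to $X_x$ and $X_x^\circ$. Indeed, a local ring $A'$ of $X_x$ is ind-\'etale over a local ring $A$ of $X$ of the same dimension. A normalized curve $R'$ of $A'$ is a direct factor of $R\otimes_AA'$, for a normalized curve $R$ of $A$. The module $\fq/\fq^2$ commutes with flat base change, and inverting an idempotent by means of one more variable adds a free summand of rank one. So $\fd(R'/A')=\fd(R/A)R'$.
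\end{para}

\begin{lem}\label{lem:J}
Let $X$ be normal, integral and admissible.
\begin{enumerate}[label=(\arabic*)]
\item If $X$ is regular, then $\sO_X$ is of Jacobian type.
\item If $X$ is of finite type over a perfect field $k$, then $\Fitt_{\dim X}(\Omega^1_{X/k})$ is of Jacobian type.
\item If $X$ is of finite type over a field or over $\Z$, then all high powers of the radical ideal $\fs$ of $X_\sing$ are of Jacobian type.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), both $A[T]$ and $R$ are regular, so $\fq/\fq^2$ is free of rank $h$.

For (2) and (3) we may assume $X=\Spec P/\fa$, where $P$ is a polynomial ring in $x_1,\dots,x_m$ over the base and $\fa$ has height $g$. Let $A=\sO_{X,z}$ and write $R=A[T]/\fq=P_z[T]/\fQ$. Then $\fQ/\fQ^2$ is free of rank $h+g$, and the sequence
\[\fa\otimes_PR\to\fQ/\fQ^2\to\fq/\fq^2\to0\]
is exact. So $\fd=\fd(R/A)$ is generated by the $g\times g$ minors of the first map. A derivation of $P$ extends to $P_z[T]$ and induces a linear form on $\fQ/\fQ^2$. Let $J_0\subset\sO_X$ be generated by the $g\times g$ determinants $\det(\partial_i a_j)$, where $a_j\in\fa$ and the $\partial_i$ are arbitrary derivations of $P$. By the Cauchy--Binet formula, $J_0R\subset\fd$. This proves (2). Over any field, Zariski's Jacobian criterion \cite[\S30]{Mat} gives $\Var(J_0)=X_\sing$, which proves (3) in that case.

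It remains to treat $X$ flat over $\Z$. By the result over $\Q$, there are integers $M,a\ge1$ with $M\fs^a\subset J_0$. At a prime $p|M$ we use a $p$-derivation, as in the regularity criteria of \cite{HJ} and \cite{Sa}. Consider the operators
\[\psi_0(f)=\frac{f(x^p,T^p)-f(x,T)^p}{p},\qquad\psi_i(f)=\Big(\frac{\partial f}{\partial x_i}\Big)^p\quad(1\le i\le m)\]
on $P[T]$. Let $J_p\subset\sO_X$ be generated by $p$ and the $g\times g$ minors of the matrices $(\psi_i(a_j))$ with $a_j\in\fa$.

For any ideal $\fn$ of $P$ or of $P[T]$, the $\psi_i$ induce additive Frobenius-linear maps from $\fn/\fn^2$ to the quotient ring modulo $(\fn,p)$. Suppose $\fn\subset P$ is a maximal ideal containing $p$. Then $\fn/\fn^2$ has a basis $p,f_1,\dots,f_m$ with $(\partial f_j/\partial x_i)$ invertible modulo $\fn$. As $\psi_0(p)\equiv1$ and $\psi_i(p)=0$ for $i>0$, the matrix of the $\psi_i$ on this basis is invertible. If $\fn$ is a regular point of $X$, then $\fa$ contains $g$ elements which are independent in $\fn/\fn^2$, and so $\fn\notin\Var(J_p)$. Hence there is a $b$ with $\fs^b\subset J_p$ for all $p|M$. On the other hand, after localizing, the $\psi_i$ give Frobenius-linear maps $\fQ/\fQ^2\to R/p$. So the Cauchy--Binet formula yields $J_pR\subset\fd^p+pR$.

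We may assume $\fs R\ne0$. Let $v$ be the valuation of a maximal ideal of $R$. We have $v(\fd)\le v(M)+a\,v(\fs)$, which suffices if $v(M)=0$. Otherwise $v$ has residue characteristic $p|M$, and
\[\min\{p\,v(\fd),v(p)\}\le b\,v(\fs).\]
Thus either $v(\fd)\le b\,v(\fs)$, or $v(M)\le Mb\,v(\fs)$. In all cases $v(\fd)\le(a+Mb)v(\fs)$.
\end{proof}

\begin{prop}\label{prop:van}
Let $A$ be an excellent normal local domain of dimension $d\ge2$, with punctured spectrum $X^\circ$. Let $I\ne0$ be an ideal and let $J$ be of Jacobian type. Let $c$ be a closed point of $X^\circ$ outside $\Var(IJ)$, with normalized curve $R$, and let $n\ge0$. If $\alpha\in K_{n+1}(c)$ lies in $V_v^{v(IJ)}$ for all maximal ideals $v$ of $R$, then its class in $C_{n+1}(X^\circ,IJ)$ is zero.
\end{prop}

\begin{proof}
By Lemma \ref{lem:approx} we may assume $\alpha=\{f,u_1,\dots,u_n\}$, with entries in $R^\times$ and $f-1\in IJR$.

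Use the notation of \ref{para:J}. The rank of $\fq/\fq^2$ is at least $h$ by Krull's theorem, and at most $h$ because $0\neq JR\subset\fd(R/A)$. Choose $s_1,\dots,s_h\in\fq$ which give a basis of $\fq/\fq^2$ modulo torsion. They form a regular system of parameters of $A[T]_\fq$, and we are free to change them by elements of $\fq^2$. For $i\le N$, add to $s_i$ a high power of a monic polynomial in $\fq\cap A[T_i]$. The homogeneous part of $s_i$ of highest degree is then a power of $T_i$. Hence
\[B=A[T]/(s_1,\dots,s_N)\]
is finite over $A$. From now on $\fq$ denotes the kernel of $B\to R$, and $t_j\in\fq$ is the image of $s_{N+j}$, for $1\le j\le d-1$.

Put $Y_j=\Spec B/(t_1,\dots,t_j)$. By prime avoidance \cite[Exercise 16.8]{Mat} we can successively change $t_j$ modulo $\fq^2$ so that it vanishes on no irreducible component of $Y_{j-1}$, of $Y_{j-1}\cap\Var(I)$, or of $Y_{j-1}\cap\Var(J)$, apart from those contained in $\Spec R$. Now $\Spec R\cap\Var(IJ)$ consists of closed points, $\dim A/I\le d-1$, and $\dim A/J\le d-2$ by normality. Therefore
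\begin{equation}\label{eq:dim}
\dim Y_{d-2}\le2,\qquad\dim (Y_{d-2}\cap\Var(J))\le0,\qquad\dim (Y_{d-1}\cap\Var(I))\le0.
\end{equation}
The local ring of $Y_{d-2}$ at $\fq$ is a discrete valuation ring, with prime element $t=t_{d-1}$ and residue field $k(c)$. Let $S$ be the normalization of the component of $Y_{d-2}$ through $\fq$, and let $S^\circ$ be the complement of its closed points. Then $S^\circ$ is one-dimensional and finite over $X^\circ$.

Let $\fb\subset B$ be the zeroth Fitting ideal of $\fq/(t_1,\dots,t_{d-1})$. It annihilates this module, so it vanishes at all points of $Y_{d-1}\setminus\Spec R$. Since Fitting ideals commute with base change, $\fb R=\fd(R/A)\supset JR$. Thus $f-1$ is the image of some $b\in I\fb$. Multiply $b$ by an element of $1+\fq$ which lies in all maximal ideals of $B$ not containing $\fq$. Then $1+b\in B^\times$. As $B$ is semi-local, the $u_i$ lift to $\tilde u_i\in B^\times$. Put
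\[\beta=\{t,1+b,\tilde u_1,\dots,\tilde u_n\}\in K_{n+2}(k(S)).\]
By \eqref{eq:dim}, $J$ is the unit ideal on $S^\circ$, and $t$ is a unit at the points of $S^\circ$ over $\Var(I)$. So $\beta$ satisfies the modulus condition for $IJ$ on $S^\circ$. Its tame symbol at $\fq$ is $\alpha$. At every other zero of $t$ on $S^\circ$ the function $b$ vanishes, and so does the tame symbol of $\beta$. Hence $\alpha=0$ in $C_{n+1}(S^\circ,IJ)$, and we push forward to $X^\circ$.
\end{proof}

\begin{prop}\label{prop:pur}
Let $A$ be an excellent regular local ring of dimension $d\ge2$, with residue field $k$ and punctured spectrum $X^\circ$. For all $n\ge 0$, the Gersten differential induces an isomorphism $C_{n+1}(X^\circ,\sO)\xrightarrow{\simeq}K_n(k)$.
\end{prop}

\begin{proof}
Choose a quotient $R_0$ of $A$ which is a discrete valuation ring, with generic point $c_0$. Let $C'\subset C_{n+1}(X^\circ,\sO)$ be the image of $K_{n+1}(c_0)$. By Proposition \ref{prop:van} with $I=J=A$, the group $C'$ maps bijectively to $K_n(k)$. We must show that $C'$ is the whole group.

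Let $R$ be a normalized curve with generic point $c$, let $v$ be a maximal ideal of $R$ with residue field $l$, and let $\bar u_1,\dots,\bar u_n\in l^\times$. By Proposition \ref{prop:van} again, it suffices to find one $\alpha\in K_{n+1}(c)$ with class in $C'$, whose tame symbol is $\{\bar u_1,\dots,\bar u_n\}$ at $v$ and zero at the other maximal ideals.

By successively lifting minimal polynomials, we find a discrete valuation ring $R_1\supset R_0$, finite over $R_0$, with residue field $l$. The finite $A$-algebra $Q=R\times_lR_1$ has embedding dimension at most two at each maximal ideal. Write $Q=A[T_1,\dots,T_N]/\fq$. By the Chinese remainder theorem, $\fq$ contains elements $s_1,\dots,s_{N+d-2}$ which are part of a regular system of parameters at each maximal ideal containing $\fq$. As in the previous proof, we change the first $N$ of them modulo $\fq^2$ so that $B=A[T]/(s_1,\dots,s_{N+d-2})$ is finite over $A$.

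The ring $B$ is regular of dimension two at the closed points of $\Spec Q$. Being connected, $\Spec Q$ lies on a single component of $\Spec B$, and it embeds in the normalization $S$ of that component. The curves $\Spec R$ and $\Spec R_1$ are Cartier divisors on the semi-local scheme $S$, so they have global equations $a$ and $a_1$. Their scheme-theoretic intersection is $\Spec l$. Thus $a_1R$ is the maximal ideal $v$. Lift the $\bar u_i$ to units $u_i$ on $S$. The boundary of $\{a,a_1,u_1,\dots,u_n\}$ is the sum of $\alpha=\{a_1,u_1,\dots,u_n\}|_c$ and a term on $\Spec R_1$. The pushforward of the latter lies in $K_{n+1}(c_0)$. So $\alpha$ has the required properties.
\end{proof}

\section{The cycle class map}\label{sec:cycle}

\begin{para}\label{para:coh}
Let $X$ be normal, integral and admissible of dimension $d$. Let $I\ne0$ be an ideal and let $r\ge d$. Following \cite[(1.3)]{KS}, we consider the sheaf
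\[\sK=K^M_r(\sO_X,I)=\Ker\big(K^M_r(\sO_X)\to K^M_r(\sO_X/I)\big)\]
on $X_\tau$, where $K^M_r$ is defined by symbols of units and Steinberg relations. For $r\geq 1$ its stalks are generated by the symbols with an entry in $1+I$ \cite[Lemma 1.3.1]{KS}.

We recall the coniveau description of its top cohomology, cf.\ \cite[\S1]{KS}. For $z\in X^{(e)}$ put $H_z=H^e_z(X_\tau,\sK)$. The groups $E^e=\bigoplus_{z\in X^{(e)}}H_z$ form a complex $(E^\bullet,\delta)$. Cohomology with support in $z$ vanishes in degrees $>e$, and hence
\begin{equation}\label{eq:top}
H^d(X_\tau,\sK)=\Coker(\delta:E^{d-1}\to E^d).
\end{equation}
The localization sequence of $X_z$ and \ref{para:UV} give
\begin{equation}\label{eq:loc}
H_z=K_r(k(X))/V_z^{v_z(I)}\quad(e=1),\qquad H_z\cong H^{e-1}(X_z^\circ,\sK)\quad(e\ge2).
\end{equation}
For $s\in X^{(e-1)}$, the component $H_s\to H_z$ of $\delta$ is the sum of the maps $H_s\to H_{s'}\to H^{e-1}(X_z^\circ,\sK)\to H_z$, over the points $s'\in X_z^\circ$ above $s$.

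For $z\in X^{(e)}\setminus\Var(I)$, the map from $\sK$ to the Gersten complex induces Kato's residue homomorphism
\[\mathrm{res}_z:H_z\to K_{r-e}(z),\]
see \cite{Ka86} and \cite[2.1]{KS}. These maps commute with ind-\'etale pullback. We normalize their signs so that they carry $\delta$ to the Gersten differential.
\end{para}

\begin{thm}\label{thm:main}
Let $X$ be a normal integral admissible scheme of dimension $d$, and let $J$ be an ideal of Jacobian type. Let $I\ne0$ be an ideal, $n\ge0$, $r=d+n$ and $U=X\setminus\Var(IJ)$.
\begin{enumerate}[label=(\arabic*)]
\item For every $z\in U$, the map $\mathrm{res}_z$ is bijective.
\item The map $\theta:Z_n(X,IJ)\to H^d(X_\tau,\sK)$ given by the inverses of the $\mathrm{res}_x$, $x\in X_{(0)}\cap U$, induces an isomorphism
\[C_n(X,IJ)\xrightarrow{\simeq}H^d(X_\tau,K^M_{d+n}(\sO_X,I)).\]
\end{enumerate}
\end{thm}

Since $\theta$ is compatible with the change of topology, this and Lemma \ref{lem:J} give Theorem \ref{intro:main}.

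\begin{proof}
We use induction on $d$, for all $n$ at once. The case $d=0$ is trivial, so let $d\ge1$. Note that $J$ is the unit ideal at all points of codimension $\le1$.

Let $z\in X^{(e)}$ with $e\ge2$. By \ref{para:adm} and \ref{para:J}, the induction hypothesis applies to $X_z^\circ$. So \eqref{eq:loc} becomes
\begin{equation}\label{eq:ind}
H_z\cong C_{r-e+1}(X_z^\circ,IJ).
\end{equation}
If $z\in U$, this identifies $\mathrm{res}_z$ with the isomorphism of Proposition \ref{prop:pur}. For $e\le1$, assertion (1) is clear. This proves (1).

We now identify $H_s$ with $K_{r-e+1}(s)$ for $s\in U\cap X^{(e-1)}$. Under \eqref{eq:ind}, the component $H_s\to H_z$ of $\delta$ sends $\alpha$ to the class of $\sum_{s'}\alpha|_{s'}$. Decompose $E^e=E^e_U\oplus E^e_\infty$, according to whether a point lies in $U$ or not, and write $\delta=\delta_U+\delta_\infty$ accordingly.

\begin{claim}\label{claim}
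Let $1\le e\le d$. The map $\delta_\infty:E_U^{e-1}\to E^e_\infty$ is surjective, and it vanishes on $G_{r-e+1}(s,IJ)$ for every $s\in U\cap X^{(e-1)}$.
\end{claim}

For $e=1$ this follows from \eqref{eq:loc} and Lemma \ref{lem:approx}. Let $e\ge2$ and $z\in X^{(e)}\setminus U$. The places of the points $s'\in X_z$ above $s$ correspond to the places of $s$ over $z$, with the same completions, and they are all boundary places. So the vanishing follows from Proposition \ref{prop:van}.

By \eqref{eq:ind}, $H_z$ is generated by the classes of elements $\alpha'\in K_{r-e+1}(s')$, where $s'$ lies above some $s\in U\cap X^{(e-1)}$. By Lemma \ref{lem:approx} there is an $\alpha\in K_{r-e+1}(s)$ which, modulo $V_v^{v(IJ)}$, equals $\alpha'$ at the places $v$ of $s'$ and vanishes at all other boundary places $v$ of $s$. By Proposition \ref{prop:van}, $\delta_\infty\alpha$ is the class of $\alpha'$ in the summand $H_z$. This proves the claim.

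Take $e=d$ in the claim. Together with \eqref{eq:top}, it shows that $\theta$ is surjective and factors through $C_n(X,IJ)$. It remains to construct a left inverse. The local symbols for the ideal $IJ$ define a map
\[\rho=\sum_{x\in X_{(0)}}\lambda_x:E^d\to C_n(X,IJ).\]
For $d=1$ it is well defined by \eqref{eq:loc}, and for $d\ge2$ by \eqref{eq:ind} and Proposition \ref{prop:rec}. On $E_U^d=Z_n(X,IJ)$ it is the quotient map. By \eqref{eq:rec} it vanishes on $\delta(E_U^{d-1})$.

Finally we check that $\delta(E^{d-1})=\delta(E_U^{d-1})$. For $d=1$ we have $E^0_\infty=0$. For $d\ge2$, the claim lets us write any $\xi\in E^{d-1}_\infty$ as $\delta_\infty\gamma$ with $\gamma\in E_U^{d-2}$. Then $\delta\delta\gamma=0$ gives $\delta\xi=-\delta(\delta_U\gamma)$. Thus $\rho$ factors through \eqref{eq:top} and is the required left inverse.
\end{proof}

\begin{cor}\label{cor:pro}
Let $X$ be an integral scheme of dimension $d$, separated and of finite type over a field or over $\Z$. Let $I\ne0$ be an ideal such that $X\setminus\Var(I)$ is regular. Then for $n\ge0$ the classes of closed points induce an isomorphism of pro-groups
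\[\{C_n(X,I^m)\}_{m\ge1}\cong\{H^d(X_\Nis,K^M_{d+n}(\sO_X,I^m))\}_{m\ge1}.\]
\end{cor}

\begin{proof}
Let $X$ be normal and let $J$ be of Jacobian type. Then $J$ contains a power of $I$. So the systems $\{I^mJ\}$ and $\{I^m\}$ are cofinal in each other, and Theorem \ref{thm:main} applies.

In general, let $\nu:X'\to X$ be the normalization. It is an isomorphism outside $\Var(I)$, so $C_n(X',I^m)=C_n(X,I^m)$. We may assume $d\ge1$. Put $r=d+n$. Let $\sV_m\subset\sV'_m$ be the images of $K^M_r(\sO_X,I^m)$ and $\nu_*K^M_r(\sO_{X'},I^m)$ in the direct image of $K^M_r$ from the generic point. Passing to these images does not change $H^d$, since the kernels are supported in codimension $\ge1$. Moreover $\nu_*$ is exact. A sheaf supported in codimension $\ge2$ has no cohomology in degrees $\ge d-1$. Hence it suffices to find, for each $m$, an $m'$ with $\sV'_{m'}\subset\sV_m$ in codimension one.

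Choose $a$ with $I^a\nu_*\sO_{X'}\subset I$. Let $A$ be the henselian local ring of an \'etale $X$-scheme at a point of codimension one over $\Var(I)$. Let $A'$ be its normalization, and write $I^aA'=tA'$. For $u\in A'^\times$, both $t$ and $tu$ lie in $IA$. So for $j\ge1$ and $x\in t^{j+1}A'$, the identity \eqref{eq:id} shows that
\[\{1+x,u\}=\{1+x,tu\}-\{1+x,t\}\in\{1+t^jA',A^\times\}.\]
We apply this $r-1$ times. As $t^mA'\subset I^mA$, we can take $m'=a(m+r-1)$.
\end{proof}

The following example shows that $J$ cannot be left out of Theorem \ref{thm:main}. It detects zero-cycles by differential forms, an idea due to Mumford \cite{Mum}.

\begin{ex}\label{ex:cone}
Let $e\ge4$, and let $X\subset\mathbf{P}^3_\CC$ be the closure of the affine cone $x^e+y^e+z^e=0$. Let $\fm$ be the ideal of the vertex $o$, and let $I$ be the ideal of the hyperplane section $D=\{z=0\}$. Then $X$ is normal and $X\setminus D$ is smooth. Near $o$ the Jacobian ideal is $J=(x^{e-1},y^{e-1},z^{e-1})$, so $v(J)=(e-1)v(\fm)$ for all places $v$. Theorem \ref{thm:main} gives
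\[H^2(X_\tau,K_2^M(\sO_X,I))\cong C_0(X,I\fm^{e-1}).\]
We show that \emph{$\theta$ does not factor through $C_0(X,I\fm^{e-4})$. In particular it does not factor through $\CH_0(X|D)$.}

The form
\[\omega=\frac{dx\wedge dy}{z^{e-1}}=\frac{dy\wedge dz}{x^{e-1}}=\frac{dz\wedge dx}{y^{e-1}}\]
is defined over $\Q$. It is regular away from $o$, also at infinity because $e\ge4$. We view it as a section of $\Omega^2_{(X\setminus o)/\Q}$. Restricting it to closed points defines a map $\phi:Z_0(X,I)\to\Omega^2_{\CC/\Q}$.

Let $f\in G_1(c,IJ)$. At a place $v$ over $o$ we have $v(f-1)>v(J)$, so $\dlog f\wedge\omega$ is regular there. It is also regular at the other boundary places. The residue theorem, applied to its image in $\Omega^1_{k(c)/\CC}\otimes_\CC\Omega^2_{\CC/\Q}$, gives $\phi(\dv f)=0$. By Theorem \ref{thm:main}, $\phi$ therefore vanishes on the kernel of $\theta$.

Choose $a,b,s\in\CC$ such that $a^e+b^e+1=0$ and $a,s$ are algebraically independent over $\Q$. The projective line $(x,y,z)=(at,bt,t)$ meets $D$ only at $t=0$. On this line
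\[\omega=t^{2-e}dt\wedge\eta,\qquad\text{where }\eta=a\,db-b\,da=a^2d(b/a)\ne0.\]
The function $f=(1-st^{e-3})/(1-t^{e-3})$ satisfies the modulus condition for $I\fm^{e-4}$. Each of its $e-3$ zeros has $t^{3-e}=s$ and contributes $ds\wedge\eta/(3-e)$ to $\phi(\dv f)$. Its poles are roots of unity and contribute nothing. Hence $\phi(\dv f)=-ds\wedge\eta\ne0$, and so $\theta(\dv f)\ne0$.
\end{ex}

\begin{rmk}
In Theorem \ref{intro:main}, the base has to be a field or $\Z$ only because of Lemma \ref{lem:J}(3). We do not know whether every normal integral admissible scheme carries an ideal of Jacobian type.
\end{rmk}

\end{document}
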